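\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{enumitem}
\setlist[enumerate,1]{label=(\alph*),leftmargin=*,topsep=1mm,itemsep=1mm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ntn}[thm]{Notation}
\newtheorem{con}[thm]{Construction}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\U}{\mathcal{U}}
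\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\Dsg}{\mathrm{D}_{\mathrm{sg}}}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\MCM}{MCM}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}

\title[Reconstruction of hypersurface singularities]{On the reconstruction of hypersurface singularities\\from triangulated categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 18G80; Secondary 13C14, 14B05, 14H20}
\keywords{Singularity category, monomorphism category, matrix factorization, plane curve, tangent cone, Serre duality.}

\begin{document}

\begin{abstract}
We prove that a plane curve singularity over an algebraically closed field is determined by its singularity category, regarded only as a linear triangulated category, and likewise by each of its stable monomorphism categories. Equivalences are not assumed to lift to dg enhancements, and the characteristic is arbitrary. For isolated hypersurface singularities of positive dimension and multiplicity at least three, the same categories determine the dimension, the multiplicity, and the tangent cone. This yields a Torelli theorem for cones over smooth projective hypersurfaces. Both results rest on the fact that triangle equivalences preserve the residue field up to suspension. The statement on curves does not extend to surfaces.
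\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

By theorems of Eisenbud and Buchweitz, the singularity category $\Dsg(R)$ of a hypersurface ring $R=S/\langle f\rangle$ agrees with the stable category of maximal Cohen--Macaulay $R$-modules and with the homotopy category of matrix factorizations of $f$, see \cite{Eis80,Buc21}. It is the first member $\M_0(R)$ of the sequence of stable monomorphism categories $\M_l(R):=\underline{\Mor}^{\mathrm m}_l(\MCM(R))$. Their objects are chains
\[
X^0\rightarrowtail X^1\rightarrowtail\cdots\rightarrowtail X^l
\]
of admissible monomorphisms of maximal Cohen--Macaulay modules. Frank and Schulze \cite{FS25} describe semiorthogonal decompositions, mutations, and dualized hom-functors of such categories over any Frobenius category.

In this article, we ask how much of $R$ can be recovered from the triangulated structure of $\M_l(R)$. Throughout, $K$ is an algebraically closed field of any characteristic, and $R$ and $R'$ are complete isolated hypersurface singularities over $K$. Equivalences and isomorphisms are $K$-linear.

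Over $\CC$, Hua and Keller \cite{HK24} recover $R$ from its dimension and the \emph{dg enhancement} of $\Dsg(R)$. Kalck \cite{Kal21} deduces that these dg categories classify the singularities up to Kn\"orrer periodicity. The underlying invariant is the Hochschild cohomology of the enhancement, which a triangle equivalence has no reason to respect. Uniqueness of enhancements for matrix factorizations is raised as a problem in \cite{CNS22}, and it fails for other triangulated categories over a field, see \cite{RSV26}.

Without enhancements, reconstruction was known in special cases. Complex simple singularities of a given dimension are distinguished by their Auslander--Reiten quivers; for positive characteristic, see \cite{Tak26}. Jasso and Muro \cite{JM22} treat compound Du Val singularities with a crepant resolution. By \cite{Kno87,BIKR08}, this includes the complex plane curves with smooth branches. Coarser invariants of singular equivalences are obtained in \cite{Mat19,Put21}.

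Our starting point is a rigidity property of the residue field.

\begin{thmA}\label{A}
Suppose that each of $R$ and $R'$ has dimension one, or has positive dimension and multiplicity at least three.
\begin{enumerate}
\item Every triangle equivalence $\Dsg(R)\to\Dsg(R')$ sends $K$ to $K$ or $\Sigma K$.
\item If $\M_l(R)$ and $\M_{l'}(R')$ are triangle equivalent, then $l=l'$, and $\Dsg(R)$ and $\Dsg(R')$ are triangle equivalent.
\end{enumerate}
\end{thmA}

It leads to our main result, which removes the enhancement from the theorem of Hua and Keller for all plane curves.

\begin{thmA}\label{B}
For reduced plane curve singularities $R$ and $R'$, the following are equivalent:
\begin{enumerate}
\item $R$ and $R'$ are isomorphic.
\item $\Dsg(R)$ and $\Dsg(R')$ are triangle equivalent.
\item $\M_l(R)$ and $\M_{l'}(R')$ are triangle equivalent for some $l,l'\in\NN$.
\end{enumerate}
\end{thmA}

By Kn\"orrer periodicity, the complex threefold singularities $uv=f(x,y)$ with $f$ reduced are thus distinguished by their triangulated singularity categories, whether or not they admit a crepant resolution. In arbitrary dimension, we recover the initial form of the equation.

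\begin{thmA}\label{C}
Suppose that $R$ and $R'$ have positive dimension and multiplicity at least three. If $\M_l(R)$ and $\M_{l'}(R')$ are triangle equivalent, then the associated graded algebras of $R$ and $R'$ are isomorphic. In particular, their dimensions and multiplicities agree, and $R\cong R'$ if both are defined by homogeneous polynomials.
\end{thmA}

Here the tangent cone is recovered as a scheme, and it need not be reduced. The restriction to curves in Theorem~\ref{B} cannot be dropped: we end with a short example of two non-isomorphic complex surface singularities whose categories $\M_l$ are equivalent for all $l$.

The proofs of Theorems~\ref{A} and~\ref{B} use traces, that is, linear maps on endomorphisms which do not distinguish $\alpha\beta$ from $\beta\alpha$. They depend only on the underlying linear category. We deform the residue field along polar curves of $f$ to show that many of its self-extensions are killed by all traces. Serre duality then forces the image of $K$ under an equivalence to be annihilated by the maximal ideal of $R'$, and such objects can be listed.

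Several of our tools have known origins. Chains of moves $\alpha\beta\rightsquigarrow\beta\alpha$ are Williams's strong shift equivalences \cite{Wil73}. Splitting a factorization off its tensor product with a Koszul complex is familiar from \cite{DM13}. The description of a curve by its conductor square is classical, see \cite[Ch.~3]{LW12}. Dyckerhoff \cite{Dyc11} reads off $f$ from the $A_\infty$-structure on the endomorphisms of the residue field, and Section~\ref{sec: cones} is a triangulated counterpart of the first step of his computation.

\smallskip

Theorem~\ref{A} is Theorem~\ref{thm: residue} of the main part. Theorems~\ref{B} and~\ref{C} follow by combining it with Theorems~\ref{thm: curves} and~\ref{thm: cones}, respectively. The surfaces are given in Proposition~\ref{prp: surfaces}.

\section{Triangulated categories of factorizations}

In this section, we describe $\M_l(R)$ by factorizations and list its objects annihilated by the maximal ideal. Subcategories are full and closed under isomorphisms.

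\begin{ntn}
Let $S=K[[x_1,\dots,x_n]]$ with maximal ideal $\fm$. Let $f\in\fm^2$ be such that $\langle f,\partial_1f,\dots,\partial_nf\rangle$ is $\fm$-primary, and set $R:=S/\langle f\rangle$. We write $e:=\ord f$ for the multiplicity and $f_e$ for the initial form of $f$. The corresponding data for $R'$ carry a prime.

Let $H$ be the path algebra over $K$ of the quiver $0\to1\to\dots\to l$. A \textbf{factorization} is a $\ZZ/2$-graded $S\otimes_KH$-module with an odd endomorphism $d$ such that $d^2=f$. It is \textbf{finite} if the module is finitely generated and projective, that is, a chain of split monomorphisms of finite free $S$-modules. The module homomorphisms $X\to Y$ between two factorizations form a complex with differential
\[
[d,\varphi]:=d\varphi-(-1)^{|\varphi|}\varphi d.
\]
Its cohomology in parity $p$ is denoted by $\Hom^p(X,Y)$.

The homotopy category $\K_l$ of all factorizations is triangulated, with $\Hom(X,\Sigma^pY)=\Hom^p(X,Y)$. Short exact sequences which split as sequences of graded modules induce distinguished triangles. We fix signs such that each odd cycle $\varepsilon\colon Z\to X$ gives a distinguished triangle
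\begin{equation}\label{eqn: triangle}
X\longrightarrow\left(X\oplus Z,\begin{pmatrix}d&\varepsilon\\0&d\end{pmatrix}\right)\longrightarrow Z\overset{\varepsilon}{\longrightarrow}\Sigma X.
\end{equation}
\end{ntn}

We use the following standard results.

\begin{thm}\label{thm: known}\
\begin{enumerate}
\item\label{known-E} \textup{(\cite{Eis80,Buc21})} For $l=0$, taking a cokernel of $d$ is a triangle equivalence from the homotopy category of finite factorizations to $\underline{\MCM}(R)\simeq\Dsg(R)$.
\item\label{known-A} \textup{(\cite{Aus78})} The category $\Dsg(R)$ is hom-finite with Serre functor $\Sigma^{n-2}$.
\item\label{known-G} \textup{(\cite[Prop.~A.2]{KMV11})} The only thick subcategory of $\Dsg(R)$ containing $K$ is $\Dsg(R)$.\qed
\end{enumerate}
\end{thm}

\begin{prp}
The termwise cokernel is a triangle equivalence from the homotopy category of finite factorizations to $\M_l(R)$. This category is hom-finite and Krull--Schmidt.
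\end{prp}

\begin{proof}
Finite factorizations form a Frobenius category whose projectives are the contractible objects. The projectives of $\Mor^{\mathrm m}_l(\MCM(R))$ are its chains of free modules, see \cite[\S2]{FS25}. The cokernel functor is exact and preserves projectives. So it induces a triangulated functor.

On both sides, each chain is an iterated extension of chains $(0=\dots=0\to A=\dots=A)$. If the first $A$ is at position $j$, then the stable morphisms from this chain to $Y$ are the stable morphisms $A\to Y^j$. Hence the equivalence and hom-finiteness follow from Theorem~\ref{thm: known} by the five lemma. The Krull--Schmidt property holds since $S$ is complete.
\end{proof}

We identify $\M_l(R)$ with the subcategory of $\K_l$ of objects isomorphic to finite factorizations.

\begin{con}[Koszul factorizations]\label{con: koszul}
Let $\Lambda$ be the exterior algebra over $K$ on $\xi_1,\dots,\xi_n$. We regard $\xi_i$ as a multiplication operator and denote the dual contraction by $\iota_i$. Set $d_0:=\sum_ix_i\iota_i$ and $\Kos:=(S\otimes\Lambda,d_0)$. The difference quotients $\nabla_ig\in K[[x,y]]$ of $g\in S$ satisfy
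\[
g(x)-g(y)=\sum_i(x_i-y_i)\nabla_ig(x,y),\qquad\ord\nabla_ig\geq\ord g-1.
\]
For an \textbf{arc} $\gamma\in(tK[[t]])^n$, we equip $P_\gamma:=S[[t]]\otimes\Lambda$ with the odd $S[[t]]$-linear operators
\[
d:=\sum_j\bigl((x_j-\gamma_j)\iota_j+\nabla_jf(x,\gamma)\xi_j\bigr),\qquad
\theta_i:=\partial_i(d)-\sum_j\nabla_j(\partial_if)(x,\gamma)\xi_j,
\]
where $\partial_i(d)$ is obtained by differentiating the coefficients of $d$. They satisfy
\begin{equation}\label{eqn: koszul}
d^2=f-f(\gamma),\qquad[d,\xi_i]=x_i-\gamma_i,\qquad[d,\theta_i]=(\partial_if)(\gamma).
\end{equation}
For the last identity, differentiate the first one and use the second.

The quotient $P:=P_\gamma/tP_\gamma$ is a finite factorization of $f$, independent of $\gamma$. The $\theta_i$ induce cycles on it. Up to suspension, $P$ corresponds to $K\in\Dsg(R)$, see \cite[\S2]{Dyc11}.
\end{con}

\begin{lem}\label{lem: resolution}
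Let $Y$ and $Z$ be finite factorizations, and let $E$ be a $\ZZ/2$-graded complex of finitely generated projective $H$-modules. Then the augmentations
\[
P\otimes_KE\to E\qquad\text{and}\qquad\Kos\otimes_SY\to Y/\fm Y
\]
become isomorphisms under $\Hom^*(Z,-)$. In particular, $\Kos\otimes_SY\cong P\otimes_K(Y/\fm Y)$ in $\M_l(R)$.
\end{lem}

\begin{proof}
In both cases, the induced map of hom-complexes is surjective. Its kernel $(L,\delta)$ carries a finite grading by the degree in $\Lambda$. The only component of $\delta$ which lowers this degree is induced by $d_0$. It is exact on $L$, since $\Kos$ resolves $K$ and $Z$ is projective. Choose a $K$-linear contraction $h$ of degree one for it. Then $\delta h+h\delta$ is the identity plus terms of positive degree. This is a null-homotopic automorphism of $L$, so $L$ is acyclic. The last claim follows from the Yoneda lemma.
\end{proof}

\begin{ntn}
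For $X\in\M_0(R)$, let $F(X)$ be the cohomology of $X/\fm X$. Each finite factorization is the sum of a contractible one and one with $d\equiv0$ modulo $\fm$. So $F(X)=0$ only if $X\cong0$. We have $F(P)=\Lambda$. Set $V:=\bigoplus_iK\iota_i$, and write $\iota_v:=\sum_iv_i\iota_i$ for $v\in K^n$.
\end{ntn}

\begin{lem}\label{lem: End}
Both $\End^0(P)$ and $\End^1(P)$ have dimension $2^{n-1}$. If $e\geq3$, then $F$ identifies $\End^*(P)$ with the exterior algebra $\bigwedge V\subseteq\End_K(\Lambda)$, and $F(\theta_i)=\iota_i$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem: resolution}, $\End^*(P)\cong\Hom^*(P,K)=\Hom_K(\Lambda,K)$. If $e\geq3$, then $\theta_i\equiv\iota_i$ modulo $\langle x,t\rangle$. So the image of $\End^*(P)$ under $F$ contains $\bigwedge V$, and the claim follows by counting dimensions.
\end{proof}

\begin{con}[Intervals]
The indecomposable $H$-modules are indexed by their supports, which are the nonempty intervals $I\subseteq\{0,\dots,l\}$. Let $E_I$ be the minimal projective resolution of the module with support $I$, viewed as a $\ZZ/2$-graded complex. This module has endomorphism ring $K$ and no self-extensions. By the K\"unneth formula, the triangulated functor
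\[
-\otimes E_I\colon\M_0(R)\to\M_l(R)
\]
is fully faithful. The $j$th term of $X\otimes E_I$ is isomorphic to $X$ in $\M_0(R)$ if $j\in I$, and to zero otherwise. For $I=\{s\}$, the image of this functor is the subcategory $\Gamma^s$ of \cite{FS25}.
\end{con}

We say that $Y\in\M_l(R)$ is \textbf{annihilated by $\fm$} if $\fm\cdot\id_Y=0$ in $\M_l(R)$.

\begin{prp}\label{prp: killed}
The indecomposable objects of $\M_l(R)$ annihilated by $\fm$ are the objects $X\otimes E_I$, where $X$ is an indecomposable summand of $P\oplus\Sigma P$ and $I$ is an interval.
\end{prp}

\begin{proof}
These objects are indecomposable, and they are annihilated by $\fm$ due to \eqref{eqn: koszul}.

Conversely, suppose that each $x_i$ is null-homotopic on a finite factorization $Y$. The same then holds on the tensor product of $Y$ with any complex of $S$-modules. So the successive cones of $x_1,\dots,x_n$ split, and $Y$ is a summand of $\Kos\otimes_SY\cong P\otimes_K(Y/\fm Y)$.

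Since $H$ is hereditary, the cycles of $Y/\fm Y$ form a direct summand in each parity. Hence $Y/\fm Y$ is a sum of two-term projective resolutions and their suspensions. It is therefore homotopy equivalent to a sum of complexes $E_I$ and $\Sigma E_I$. The Krull--Schmidt property yields the claim.
\end{proof}

\section{Traces and cones}

In this section, we produce endomorphisms on which all traces vanish.

\begin{dfn}
Let $\U$ be a triangulated subcategory of $\K_l$ and $p\in\ZZ/2$. A \textbf{trace} of parity $p$ on $\U$ is a family $\tau$ of linear maps from the spaces $\End^p(X)$, $X\in\U$, to a fixed vector space such that
\[
\tau(\alpha\beta)=\tau(\beta\alpha)\qquad\text{for all }\alpha\in\Hom^0(Y,X),\ \beta\in\Hom^p(X,Y).
\]
An endomorphism is \textbf{traceless} in $\U$ if all traces of its parity vanish on it.
\end{dfn}

\begin{rmk}\label{rmk: traces}\
\begin{enumerate}
\item\label{traces-sum} Traces are invariant under isomorphisms. The trace of an endomorphism of a direct sum is the sum of the traces of its diagonal entries.
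\item\label{traces-equiv} Even traces make sense on any $K$-linear category. So even traceless endomorphisms are preserved by all $K$-linear equivalences.
\item\label{traces-Serre} By Theorem~\ref{thm: known}.\ref{known-A}, there is a $K$-valued trace $\tr$ of parity $n$ on $\M_0(R)$ for which all pairings $(\alpha,\beta)\mapsto\tr(\alpha\beta)$ are perfect.
\end{enumerate}
\end{rmk}

A trace need not be additive on endomorphisms of distinguished triangles. The next lemma is our substitute for additivity. For a cycle $s\colon X\to X$ of parity $q$, we write
\[
C(s):=\left(X\oplus X,\begin{pmatrix}d&s\\0&-(-1)^qd\end{pmatrix}\right),
\]
where the parity of the second summand is shifted by $q+1$. This is a cone of $s\colon\Sigma^qX\to X$.

\begin{lem}\label{lem: cone}
Let $X\in\U$. Let $t,\theta\colon X\to X$ be cycles of parities $0$ and $p$ such that $t\theta=\theta t$ and some power of $\theta$ is null-homotopic. Then the endomorphism $\operatorname{diag}(\theta,(-1)^p\theta)$ of $C(t)$ is traceless in $\U$.
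\end{lem}

\begin{proof}
Let $s$ be a homogeneous cycle with $s\theta=\theta s$. Then $C(s)\in\U$, and $\theta_s:=\operatorname{diag}(\theta,(-1)^p\theta)$ is a cycle of parity $p$ on $C(s)$. Using $d\theta=(-1)^p\theta d$, one checks that
\[
\alpha:=\operatorname{diag}(1,\theta)\colon C(s\theta)\to C(s)\qquad\text{and}\qquad
\beta:=\operatorname{diag}(\theta,(-1)^p)\colon C(s)\to C(s\theta)
\]
are cycles of parities $0$ and $p$. They satisfy $\alpha\beta=\theta_s$ and $\beta\alpha=\theta_{s\theta}$. For any trace $\tau$ and any $N\in\NN$, it follows that
\begin{equation}\label{eqn: moves}
\tau(\theta_t)=\tau(\theta_{t\theta^N})\qquad\text{and}\qquad\tau(\theta_{\id})=\tau(\theta_{\theta^N}).
\end{equation}

Choose $N$ such that $\theta^N$ is null-homotopic, and let $s$ be either $t\theta^N$ or $\theta^N$. A null-homotopy of $s$ gives a unipotent triangular isomorphism from $C(s)$ to a direct sum $X\oplus\Sigma^{Np+1}X$, which is the same for both choices of $s$. Conjugation by it does not change the diagonal entries of $\theta_s$. By Remark~\ref{rmk: traces}.\ref{traces-sum}, the two right-hand sides in \eqref{eqn: moves} agree. Finally, $\tau(\theta_{\id})=0$ since $C(\id)$ is contractible.
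\end{proof}

We apply this to the Koszul factorizations along polar curves.

\begin{prp}\label{prp: polar}
Suppose that $n\geq2$.
\begin{enumerate}
\item\label{polar-cone} The object $P$ is a cone of an endomorphism of an object of $\M_0(R)$.
\item\label{polar-trace} If $e\geq3$, then $\bigwedge^pV\subseteq\End^*(P)$ is traceless in $\M_0(R)$ for $1\leq p\leq n-2$.
\end{enumerate}
\end{prp}

\begin{proof}
Let $0\leq p\leq n-2$ and $i_1<\dots<i_p$. The ring $S/\langle f,\partial_{i_1}f,\dots,\partial_{i_p}f\rangle$ has positive dimension. Normalizing a one-dimensional integral quotient of it, we obtain an arc $\gamma\neq0$ with
\[
f(\gamma)=(\partial_{i_1}f)(\gamma)=\dots=(\partial_{i_p}f)(\gamma)=0.
\]
By \eqref{eqn: koszul}, $P_\gamma$ is a factorization of $f$. Each power $t^N$ is a split monomorphism of the underlying $S$-module. Hence the projection $C(t^N)\to P_\gamma/t^NP_\gamma$ is an isomorphism in $\K_0$. In particular, $C(t)\cong P$.

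Since the singularity is isolated, $(\partial_if)(\gamma)\neq0$ for some $i$. By \eqref{eqn: koszul}, some power $t^N$ is then $S[[t]]$-linearly null-homotopic. So $P_\gamma$ is a summand of the finite factorization $P_\gamma/t^NP_\gamma$ in $\K_0$. As idempotents split in $\M_0(R)$, we have $P_\gamma\in\M_0(R)$. This proves \ref{polar-cone}.

Suppose now that $e\geq3$ and $p\geq1$. By \eqref{eqn: koszul}, $\theta:=\theta_{i_1}\cdots\theta_{i_p}$ is a cycle on $P_\gamma$ commuting with $t$. It induces the element $\iota_{i_1}\cdots\iota_{i_p}$ of $\End^*(P)$, whose square is zero. Hence $\theta^2=[d,\eta]+t\psi$ with $S[[t]]$-linear maps $\eta$ and $\psi$. Here $\psi$ is a cycle because $t$ is injective. Thus $\theta^{2N}$ is null-homotopic, and Lemma~\ref{lem: cone} shows that $\iota_{i_1}\cdots\iota_{i_p}$ is traceless. These elements span $\bigwedge^pV$.
\end{proof}

\section{Residue fields}

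In this section, we prove Theorem~\ref{A}. Its hypothesis on $R$ reads
\begin{equation}\label{eqn: hyp}
n=2,\qquad\text{or}\qquad n\geq2\text{ and }e\geq3.
\end{equation}

\begin{prp}\label{prp: annihilated}
Suppose that $R$ satisfies \eqref{eqn: hyp}, and let $R'$ be arbitrary. For any fully faithful triangulated functor $\Psi\colon\M_0(R)\to\M_{l'}(R')$, the object $\Psi P$ is annihilated by $\fm'$.
\end{prp}

\begin{proof}
Let $a\in\fm'$. Define $z_X\in\End^0(X)$ by $\Psi(z_X)=a\cdot\id_{\Psi X}$. This is a natural endomorphism of the identity functor of $\M_0(R)$. Each $z_X$ is nilpotent, since $\End^0(\Psi X)$ has finite length over $S'$. We have to show that $z_P=0$. By Remark~\ref{rmk: traces}.\ref{traces-Serre}, this amounts to
\begin{equation}\label{eqn: goal}
\tr(z_P\varphi)=0\qquad\text{for all }\varphi\in\End^n(P).
\end{equation}

First, suppose that $n$ is even and $\varphi=\id_P$. Let $\U$ be the essential image of $\Psi$. By Proposition~\ref{prp: polar}.\ref{polar-cone}, $\Psi P\cong C(t')$ for an even cycle $t'$ on a finite factorization in $\U$. We apply Lemma~\ref{lem: cone} over $S'$ with $\theta=a$. It shows that $a\cdot\id_{\Psi P}$ is traceless in $\U$. By Remark~\ref{rmk: traces}.\ref{traces-equiv}, we get $\tr(z_P)=0$.

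This settles the case $n=2$. Indeed, if $z_P\neq0$, then $\id_P$ and $z_P$ form a basis of $\End^0(P)$ by Lemma~\ref{lem: End}, and $z_P^2=0$. Then \eqref{eqn: goal} holds, a contradiction.

Suppose now that $e\geq3$. We may assume that $\varphi\in\bigwedge^pV$ with $p\equiv n$ modulo $2$. The case $p=0$ is treated above. If $p=n$, then $z_P\varphi=0$, since $z_P$ lies in the radical of $\bigwedge V$. Otherwise, $1\leq p\leq n-2$, and $\varphi$ is traceless by Proposition~\ref{prp: polar}.\ref{polar-trace}. The naturality of $z$ makes $\tr(z\circ-)$ a trace on $\M_0(R)$. So $\tr(z_P\varphi)=0$ in this case as well.
\end{proof}

\begin{lem}\label{lem: node}
Suppose that $R$ satisfies \eqref{eqn: hyp}. Then $P$ is indecomposable, unless $R$ is the node $K[[x,y]]/\langle xy\rangle$. In that case, $P\cong X\oplus\Sigma X$ with $\End^0(X)=K$.
\end{lem}

\begin{proof}
If $e\geq3$, then $\End^0(P)$ is local by Lemma~\ref{lem: End}. If $n=2$, then $P$ corresponds to the maximal Cohen--Macaulay module $\fm R$, up to suspension. This module has two generators. If it decomposes, then $\fm R=xR\oplus yR$ for suitable coordinates $x$ and $y$. Then $f$ divides $xy$, and $R$ is the node. For the node, take $X=R/xR$.
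\end{proof}

\begin{thm}\label{thm: residue}
Suppose that $R$ and $R'$ satisfy \eqref{eqn: hyp}, and let $\Phi\colon\M_l(R)\to\M_{l'}(R')$ be a triangle equivalence. Then $l=l'$. For each interval $I$, there is an interval $J$ such that $\Phi$ restricts to a triangle equivalence
\[
\M_0(R)\simeq\M_0(R)\otimes E_I\longrightarrow\M_0(R')\otimes E_J\simeq\M_0(R').
\]
This equivalence sends $P$ to $P'$ or $\Sigma P'$.
\end{thm}

\begin{proof}
Let $X$ and $X'$ be indecomposable summands of $P$ and $P'$. By Proposition~\ref{prp: killed} and Lemma~\ref{lem: node}, the indecomposable objects of $\M_l(R)$ annihilated by $\fm$ form $\binom{l+2}{2}$ orbits under $\Sigma$, represented by the $X\otimes E_I$. Proposition~\ref{prp: annihilated}, applied to $\Phi(-\otimes E_I)$, shows that their images are annihilated by $\fm'$. The same holds for a quasi-inverse of $\Phi$. Hence $l=l'$, and $\Phi(X\otimes E_I)\cong\Sigma^pX'\otimes E_J$ for some $p$ and $J$.

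Idempotents split in $\M_0(R)$. By Theorem~\ref{thm: known}.\ref{known-G}, $\M_0(R)\otimes E_I$ is therefore the thick subcategory generated by $X\otimes E_I$, and likewise for $R'$. This yields the restricted equivalence. By Lemmas~\ref{lem: End} and~\ref{lem: node}, $R$ is a node if and only if $\End^0(X)=K$. So either both rings are nodes or neither is, and the last claim follows.
\end{proof}

Composing with $\Sigma$ if necessary, we may thus assume that an equivalence sends $K$ to $K$, or $P$ to $P'$.

\section{Curves and conductors}

In this section, we recover a curve from its singularity category together with the residue field. The argument applies to all Gorenstein curves.

\begin{ntn}
In this section only, $R$ is any singular reduced complete Gorenstein local $K$-algebra of dimension one, with maximal ideal $\fn$ and residue field $K$. Let $Q$ be its total ring of fractions, $\tilde R$ its normalization, and $\fc:=R:\tilde R\subseteq\fn$ the conductor. Then
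\[
\tilde R\cong\prod_iK[[t_i]]\qquad\text{and}\qquad\fc\cong\prod_it_i^{c_i}K[[t_i]]\quad\text{with all }c_i\geq1.
\]
Set $\T:=\Dsg(R)\simeq\underline{\MCM}(R)$. For a maximal Cohen--Macaulay module $M$ and a finitely generated module $N$, the space $\Hom_\T(M,N)$ is the quotient of $\Hom_R(M,N)$ by the maps factoring through a free module, see \cite{Buc21} or \cite[Prop.~1.21]{Orl04}. An object of $\T$ has \textbf{rank one} if it is isomorphic to an ideal of finite colength. For example, $\tilde R\cong\fc$ has rank one.
\end{ntn}

\begin{lem}\label{lem: rank-one}
Any triangle equivalence $\Phi\colon\T\to\T'$ with $\Phi K\cong K$ preserves objects of rank one.
\end{lem}

\begin{proof}
We use induction on the colength of an ideal $I$. The case $I=R$ is trivial. Otherwise, there is a short exact sequence
\[
0\longrightarrow I\longrightarrow J\overset{\pi}{\longrightarrow}K\longrightarrow0
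\]
with an ideal $J$. If $J\cong R$, then $I\cong\fn\cong\Sigma^{-1}K$, and hence $\Phi I\cong\fn'$.

If $J\not\cong R$, then $\pi\neq0$ in $\T$, because a lift of $\pi$ to $R$ would be surjective and hence an isomorphism. By induction, $\Phi J\cong J'$ for an ideal $J'\subseteq R'$ of finite colength. Then $\Phi\pi$ is represented by a nonzero homomorphism $J'\to K$. It is surjective, and its kernel is an ideal of finite colength. Since $\Phi$ is triangulated, this kernel is isomorphic to $\Phi I$.
\end{proof}

\begin{lem}\label{lem: maximal}
We have $\End_\T(\tilde R)=\tilde R/\fc$. Any other object $I$ of rank one satisfies $\dim\End_\T(I)<\dim\tilde R/\fc$.
\end{lem}

\begin{proof}
For an ideal $I$ of finite colength, we have $\End_\T(I)=(I:I)/I(R:I)$ and $I:I\subseteq\tilde R$. As $K$ is infinite, $I\tilde R=g\tilde R$ for some $g\in I$. Then $g^{-1}\fc\subseteq R:I$, and hence $\fc\subseteq I(R:I)$. It follows that $\dim\End_\T(I)\leq\dim\tilde R/\fc$. In case of equality, $I:I=\tilde R$, and thus $I=g\tilde R\cong\tilde R$. Conversely, $I\cong\tilde R$ gives $I:I=\tilde R$ and $I(R:I)=\fc$.
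\end{proof}

\begin{lem}\label{lem: subring}
The subalgebra $R/\fc\subseteq\tilde R/\fc=\End_\T(\tilde R)$ is spanned by the identity and the endomorphisms which are traceless in $\T$.
\end{lem}

\begin{proof}
Let $\varphi$ be an endomorphism of a maximal Cohen--Macaulay module $M$. It preserves the projective $\tilde R$-module $\tilde RM\subseteq Q\otimes_RM$. So its trace over $Q$ lies in $\tilde R$. If $\varphi$ factors through a free $R$-module, this trace lies in $R$. We obtain an even trace on $\T$ with values in $\tilde R/R$. On $\End_\T(\tilde R)$, it is the canonical projection. Hence the traceless endomorphisms of $\tilde R$ lie in $R/\fc$.

Conversely, let $a\in\fn$, and let $M$ be a module of finite length. Multiplication by $a$ on $M$ factors as $M\twoheadrightarrow aM\hookrightarrow M$. The reverse composition is multiplication by $a$ on $aM$. By induction on the length, $a\cdot\id_M$ is traceless in $\T$. This applies to $M=\tilde R/R$, which is isomorphic to $\tilde R$ in $\T$.
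\end{proof}

\begin{thm}\label{thm: curves}
If there is a triangle equivalence $\Phi\colon\T\to\T'$ with $\Phi K\cong K$, then $R\cong R'$.
\end{thm}

\begin{proof}
By Lemma~\ref{lem: rank-one}, $\Phi$ and its quasi-inverse preserve objects of rank one. Then $\Phi\tilde R\cong\tilde R'$ by Lemma~\ref{lem: maximal}. So $\Phi$ induces an isomorphism of algebras $\phi\colon\tilde R/\fc\to\tilde R'/\fc'$. By Lemma~\ref{lem: subring}, it maps $R/\fc$ onto $R'/\fc'$.

After renumbering the branches, $\phi$ is a product of isomorphisms $K[[t_i]]/\langle t_i^{c_i}\rangle\to K[[t_i']]/\langle (t_i')^{c_i}\rangle$. Lift the image of each $t_i$ to a uniformizer of $K[[t_i']]$; if $c_i=1$, any uniformizer will do. This lifts $\phi$ to an isomorphism $\tilde R\to\tilde R'$. It maps $R$, which is the preimage of $R/\fc$, onto $R'$.
\end{proof}

\section{Tangent cones}\label{sec: cones}

In this section, we return to hypersurfaces and assume that $e\geq3$. We read off $e$ and $f_e$ from the iterated self-extensions of $P$ which vanish in $\M_0(R)$. The \textbf{linear part} of an element of $\End^1(P)\subseteq\bigwedge V$ is its component in $V$.

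\begin{dfn}
A \textbf{tower} of length $r$ consists of objects $N_1=P,N_2,\dots,N_r$ of $\M_0(R)$ and distinguished triangles
\[
P\xrightarrow{\;i_{j+1}\;}N_{j+1}\xrightarrow{\;q_j\;}N_j\xrightarrow{\;\varepsilon_j\;}\Sigma P\qquad\text{for }1\leq j<r.
\]
Set $i_1:=\id_P$. The tower has \textbf{direction} $v\in K^n$ if each $\varepsilon_ji_j$ has linear part $\iota_v$. It is \textbf{closed} if $N_r\cong0$. In that case, $\varepsilon_{r-1}$ is an isomorphism, and we set
\[
\rho:=q_1\cdots q_{r-2}\,\varepsilon_{r-1}^{-1}\in\Hom(\Sigma P,P)=\End^1(P).
\]
\end{dfn}

\begin{lem}\label{lem: exist}
If $f_e(v)\neq0$, then there is a closed tower of length $e$ and direction $v$.
\end{lem}

\begin{proof}
Set $\gamma:=-vt$. As $t^e$ divides $f(\gamma)$, the quotients $N_j:=P_\gamma/t^jP_\gamma$ for $j\leq e$ are finite factorizations of $f$. The sequences $t^jP_\gamma/t^{j+1}P_\gamma\rightarrowtail N_{j+1}\twoheadrightarrow N_j$ define a tower. Here $\varepsilon_ji_j$ is the coefficient of $t$ in $d$, which is $\iota_v$ modulo $\fm$.

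The complex $N_e/\fm N_e=\Lambda[t]/\langle t^e\rangle$ has differential $t\iota_v+t^{e-1}\xi$ for some $\xi\in\Lambda^1$. By \eqref{eqn: koszul}, $\iota_v\xi+\xi\iota_v=\pm f_e(v)\neq0$. Hence $\Lambda=\ker\iota_v\oplus\ker\xi$, and $\iota_v$ and $\xi$ are isomorphisms between these summands, in opposite directions. So $N_e/\fm N_e$ is a sum of copies of the exact periodic complex over $K[t]/\langle t^e\rangle$ with maps $t$ and $t^{e-1}$. Thus $F(N_e)=0$.
\end{proof}

An equivalence need not preserve the special form of these towers. We therefore analyze arbitrary ones.

\begin{prp}\label{prp: towers}\
\begin{enumerate}
\item\label{towers-length} Every closed tower has length at least $e$.
\item\label{towers-value} For a closed tower of length $e$ and direction $v\neq0$, the linear part of $\rho$ is $\lambda\iota_v$, where $\lambda f_e(v)=(-1)^{e-1}$.
\end{enumerate}
\end{prp}

\begin{proof}
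Consider a tower of length $r\leq e$. Up to isomorphism, $N_{j+1}=P\oplus N_j$ is given by \eqref{eqn: triangle} for an odd cycle $\varepsilon_j\colon N_j\to P$. Let $\iota_{v_j}$ be the linear part of $\varepsilon_ji_j$. By Lemma~\ref{lem: End}, the reduction of $\varepsilon_ji_j$ modulo $\fm$ acts on $\Lambda^1$ as $\iota_{v_j}$.

For $1\leq j\leq r$, we construct even elements $s_j\in N_j$ lifting $1\in P$ and elements $y_j\in K[x]_{e-j}\otimes\Lambda^1$ such that
\begin{equation}\label{eqn: zigzag}
ds_j\equiv i_j(y_j)\mod\fm^{e-j+1}N_j,\qquad d_0y_1=f_e,\qquad d_0y_{j+1}=-\iota_{v_j}y_j.
\end{equation}
Take $s_1:=1$, and let $y_1$ be the initial form of $ds_1=\sum_i\nabla_if(x,0)\xi_i$. Given $s_j$ and $y_j$ with $j<r$, consider $s_{j+1}:=(w,s_j)$ for an even element $w\in P$. Then $ds_{j+1}=(b,ds_j)$, where $b:=dw+\varepsilon_js_j$, and
\begin{equation}\label{eqn: db}
db=fw-\varepsilon_jds_j\equiv-\iota_{v_j}y_j\mod\fm^{e-j+1}P.
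\end{equation}

We adjust $w$ using two facts. On $P$, the operator $d-d_0$ has coefficients in $\fm^2$, and the complex $(K[x]\otimes\Lambda,d_0)$ is exact in positive exterior degrees. Suppose that $b\in\fm^cP$, and let $b_c$ be its component of degree $c$ in $x$.

If $c<e-j-1$, then $d_0b_c=0$ by \eqref{eqn: db}. As $b_c$ is odd, it is a $d_0$-boundary. So a change of $w$ achieves $b\in\fm^{c+1}P$. We may thus assume that $c=e-j-1$.

Then \eqref{eqn: db} gives $d_0b_c=-\iota_{v_j}y_j$, which has exterior degree zero. So the components of $b_c$ of exterior degree at least three are $d_0$-boundaries, and a further change of $w$ removes them. Now $y_{j+1}:=b_c$ satisfies \eqref{eqn: zigzag}, which completes the construction.

If $r<e$, then $s_r$ is a cycle modulo $\fm$. Its class in $F(N_r)$ maps to $1\neq0$ in $F(P)$. This proves \ref{towers-length}.

In the situation of \ref{towers-value}, we have $\varepsilon_1\rho=0$, since $\varepsilon_1q_1=0$ and $e\geq3$. Hence the linear part of $\rho$ is a multiple $\lambda\iota_v$ of $\iota_v$. The class of $s_{e-1}$ in $F(N_{e-1})$ is sent to $y_e$ by $F(\varepsilon_{e-1})$ and to $1$ by $F(q_1\cdots q_{e-2})$. Since $y_e\in\Lambda^1$, we obtain
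\[
1=F(\rho)(y_e)=\lambda\,\iota_vy_e.
\]
Evaluation at $x=v$ turns $d_0$ into $\iota_v$. So \eqref{eqn: zigzag} yields $\iota_vy_1(v)=f_e(v)$ and $\iota_vy_{j+1}(v)=-\iota_vy_j(v)$. As $y_e$ is constant, $\iota_vy_e=(-1)^{e-1}f_e(v)$.
\end{proof}

\begin{thm}\label{thm: cones}
Suppose that $e,e'\geq3$, and let $\Phi\colon\M_0(R)\to\M_0(R')$ be a triangle equivalence with $\Phi P\cong P'$. Then $n=n'$, $e=e'$, and $f'_e\circ\phi=cf_e$ for some $\phi\in\mathrm{GL}_n(K)$ and $c\in K^\times$.
\end{thm}

\begin{proof}
Fix an isomorphism $\Phi P\cong P'$. Then $\Phi$ and its quasi-inverse preserve closed towers. So $e=e'$ by Lemma~\ref{lem: exist} and Proposition~\ref{prp: towers}.\ref{towers-length}.

The functor $\Phi$ need not respect the identifications $\Sigma^2=\id$. We therefore consider the $\ZZ$-graded algebra $A:=\bigoplus_{i\in\ZZ}\Hom(P,\Sigma^iP)$. Let $u\in A^2$ be the central unit corresponding to $\id_P$, and let $\fr$ be the largest nilpotent graded ideal. By Lemma~\ref{lem: End}, we have $A/\fr=K[u^{\pm1}]$, and taking linear parts identifies $(A/\fr^2)^1$ with $V$. The isomorphism $A\cong A'$ given by $\Phi$ thus induces a linear isomorphism $\phi\colon K^n\to K^{n'}$ and a scalar $c\in K^\times$ such that
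\[
\Phi(\iota_v)\equiv\iota_{\phi(v)}\mod(\fr')^2\qquad\text{and}\qquad\Phi(u)\equiv cu'\mod\fr'.
\]

Given $v$ with $f_e(v)\neq0$, take the tower from Lemma~\ref{lem: exist}. Its element $\rho\in A^{-1}$ is congruent to $\lambda u^{-1}\iota_v$ modulo $\fr^2$, with $\lambda$ as in Proposition~\ref{prp: towers}.\ref{towers-value}. Its image under $\Phi$ is a closed tower of length $e$ and direction $\phi(v)$, with
\[
\rho'=\Phi(\rho)\equiv\lambda c^{-1}(u')^{-1}\iota_{\phi(v)}\mod(\fr')^2.
\]
Applying Proposition~\ref{prp: towers}.\ref{towers-value} to both towers gives $\lambda f_e(v)=\lambda c^{-1}f'_e(\phi(v))\neq0$. So the polynomials $f'_e\circ\phi$ and $cf_e$ agree on a dense subset of $K^n$.
\end{proof}

Away from characteristic two, the hypotheses on $R'$ can be dropped. For plane curves of multiplicity at least three, this is the triangulated form of Kalck's classification \cite{Kal21} among hypersurfaces.

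\begin{cor}
Suppose that $\operatorname{char}K\neq2$, $n\geq2$, and $e\geq3$. Let $R'$ be any isolated hypersurface singularity such that $\Dsg(R)$ and $\Dsg(R')$ are triangle equivalent. Then
\[
f'=g(x_1,\dots,x_n)+z_1^2+\dots+z_r^2
\]
in suitable coordinates, where $r$ is even and $S/\langle g\rangle$ has the same tangent cone as $R$. If $n=2$, then $S/\langle g\rangle\cong R$.
\end{cor}

\begin{proof}
By the splitting lemma, $f'=g+z_1^2+\dots+z_r^2$, where $g$ has order at least three in the remaining variables. There is at least one such variable, since $\Dsg(R)$ is not semisimple. By Kn\"orrer periodicity \cite{Kno87}, we may assume that $r\leq1$. By Propositions~\ref{prp: annihilated} and~\ref{prp: killed}, the image of $P$ is a summand of $P'\oplus\Sigma P'$.

Suppose that $r=1$. As in Lemma~\ref{lem: End}, $F$ identifies $\End^*(P')$ with the algebra generated by the $\iota_i$ for the variables of $g$ and by $F(\theta_{z_1})=\iota_{z_1}-\xi_{z_1}$. This algebra has a local even part and an invertible odd element. So $P'$ is indecomposable and isomorphic to $\Sigma P'$. Then $P\cong\Sigma P$, which contradicts Lemma~\ref{lem: End}.

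Hence $r=0$, and $P$ is sent to $P'$ or $\Sigma P'$. Then $n=n'$ by Lemma~\ref{lem: End}, and Theorems~\ref{thm: cones} and~\ref{thm: curves} apply.
\end{proof}

\section{Surfaces}

In this section, we show that Theorem~\ref{B} fails in dimension two. We use that coefficient fields of complete local rings are not unique.

\begin{prp}\label{prp: surfaces}
Let $f=\sum_{|\alpha|=6}c_\alpha x^\alpha\in S=\CC[[x_1,x_2,x_3]]$, where the $c_\alpha$ are algebraically independent over $\QQ$. Let $h$ be the Hessian determinant of $f$. Then the $\CC$-algebras $R:=S/\langle f\rangle$ and $R':=S/\langle f+h\rangle$ are not isomorphic, but there are $\CC$-linear triangle equivalences $\M_l(R)\simeq\M_l(R')$ for all $l\in\NN$.
\end{prp}

\begin{proof}
The $\partial_if$ form a regular sequence. The quotient of $S$ by the Jacobian ideal $J(f)\ni f$ has dimension $125$, and the form $h$ of degree $12$ spans its socle. The initial forms of $J(f+h)$ generate $J(f)$. So $J(f+h)$ has colength $125$ and does not contain $h$. However,
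\[
6h=\sum_ix_i\partial_i(f+h)-6(f+h).
\]
Hence the Tjurina number of $R'$ is smaller than that of $R$.

Write $h=\sum_\alpha h_\alpha x^\alpha$ with $h_\alpha\in\fm^6$. Extend the $c_\alpha$ to a transcendence basis $B$ of $\CC$ over $\QQ$. Define $\sigma\colon\QQ(B)\to S$ by $c_\alpha\mapsto c_\alpha+h_\alpha$, fixing the other elements of $B$. By Hensel's lemma, $\sigma$ extends uniquely to a ring homomorphism $\CC\to S$ lifting $\id_\CC$. Uniqueness of such lifts to $S/\fm^6$ shows that $\sigma(c)-c\in\fm^6$ for all $c\in\CC$. Setting $\sigma(x_i):=x_i$ gives a continuous ring automorphism of $S$ with $\sigma(f)=f+h$. It induces triangle equivalences $\M_l(R)\to\M_l(R')$ which are semilinear with respect to $\sigma$.

These equivalences are $\CC$-linear provided that $\fm^6=\sigma(\fm^6)$ acts trivially on $\M_l(R)$. To verify this, extend $\partial/\partial c_\alpha$ to a derivation $D$ of $\CC$, and then coefficientwise to $S$. Projective $H$-modules are defined over $\QQ$. So $D$ can be applied to the differential of a finite factorization. From $d^2=f$, we obtain $[d,D(d)]=D(f)=x^\alpha$, as desired.
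\end{proof}

\end{document}
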